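\documentclass[reqno]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title[Blowup for covariant Euler-Poincar\'e equations]
{Blowup for Covariant Euler-Poincar\'e Equations: Wave Maps into Any Curved Analytic Target}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $N$ be a real-analytic Riemannian manifold which is not flat. We prove that wave maps from $\R^{1+d}$ to $N$ blow up from smooth data for every $d\ge d_0$, where $d_0$ does not depend on $N$. The solutions remain H\"older continuous and take values in an arbitrarily small ball. In these dimensions, the Euler-Poincar\'e equations of an invariant metric on a Lie group are therefore globally regular if and only if the metric is flat.
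\end{abstract}

\maketitle

\section{Introduction}

Castrill\'on L\'opez, Ratiu and Shkoller \cite{CRS} showed that the critical sections of a $G$-invariant Lagrangian on a principal bundle over $M$ correspond locally to the flat connections $\sigma$ which solve the covariant Euler-Poincar\'e equations. On a trivial bundle, the two conditions read
\begin{equation}\label{EP}
\operatorname{div}\frac{\delta l}{\delta\sigma}=-\operatorname{ad}^*_\sigma\frac{\delta l}{\delta\sigma},\qquad d\sigma=\tfrac12[\sigma,\sigma].
\end{equation}
Let $l$ be the quadratic Lagrangian of a right-invariant metric on $G$. If $M=\R$, conservation of energy makes every solution global. If $M$ is Minkowski space $\R^{1+d}$, then (\ref{EP}) is the equation of wave maps into $G$, and one would like to know for which metrics global existence survives.

Call a complete Riemannian manifold \emph{globally regular} in dimension $d$ if all smooth wave map data which are constant and at rest outside a compact set have global smooth solutions. For $d=2$, closed targets without harmonic spheres are globally regular \cite{ST}, and the converse is known in many cases \cite{Co}. For $d\ge3$, self-similar singularities are known for spheres \cite{Sh}, and for specially constructed negatively curved targets when $d=7$ \cite{CST}, $d\ge8$ \cite{DG} and $d=6$ \cite{We}. These examples use the rotational symmetry of the target to reach an ordinary differential equation.

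We settle the question for analytic metrics in high dimensions: \emph{there is an absolute constant $d_0$ such that, for $d\ge d_0$, a complete real-analytic manifold is globally regular if and only if it is flat.} No symmetry and no sign of the curvature are assumed. The singularity can be placed at any point where the curvature is not zero, and the map stays H\"older continuous in the backward light cone of the singular point (Theorem \ref{main}). Thus neither a small convex range nor continuity prevents blowup. Our $d_0$ is very large, and we make no claim for $3\le d<d_0$ or for metrics that are merely smooth.

The solution is an infinite sequence of stages, in each of which oscillating beams interact through the curvature tensor. Pairs of strong beams first amplify signals which are present in the data with superpolynomially small size. The signals then scatter one another many times, and this produces beams of much higher frequency, which drive the next stage. Both steps lose a fixed power of the large parameter. Focusing in many extra variables recovers the loss.

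Cascades in which each layer amplifies the next are due, for fluids, to C\'ordoba and Mart\'inez-Zoroa \cite{CM}. Prescribing corrections at the end of the amplification, so that they are not amplified themselves, is used in the recent constructions for the unforced Euler equations (see \cite{ABC} and the references there). We also borrow the idea of a self-reproducing machine from \cite{Ta}, that of a designed set of four-wave resonances from \cite{CKSTT}, and the profile formalism from \cite{JMR}. Instabilities of resonant oscillations are studied in \cite{LT}, and our finite iteration is of the kind used in \cite{Ne}.

\section{Preliminaries and notations}

\subsection{The equation}

Let $N$ be real-analytic, and use normal coordinates at a point $p$ where the curvature tensor $R$ is not zero. Let $e_1,e_2$ be an orthonormal basis of a plane $\Pi\subset T_pN$ whose sectional curvature $\varkappa$ has the largest modulus. Then $\varkappa\ne0$, and the first variation gives
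\begin{equation}\label{plane}
R(e_1,e_2)e_2=\varkappa e_1,\qquad R(e_2,e_1)e_1=\varkappa e_2.
\end{equation}
Put $\mathcal N=\{y: R(y,e)e'=0\text{ for all }e,e'\in\Pi\}$. By the Bianchi identity, $R$ vanishes whenever one argument is in $\mathcal N$ and the other two are in $\Pi$.

A dot denotes the product of signature $(-,+,\dots,+)$, and $Q(f,g)=\partial^\mu f\otimes\partial_\mu g$. The map $u=\exp_Uv$ is a wave map exactly when
\begin{equation}\label{E}
\mathcal E(U,v):=\Box v+H\Box U+H_0Q(U,U)+H_1Q(U,v)+H_2Q(v,v)=0.
\end{equation}
The coefficients are analytic in $(U,v)$, and $H(U,0)=\mathrm{Id}$. Since $H_2(U,\cdot)$ is the Christoffel symbol of normal coordinates at $U$, we have $H_2(U,0)=0$, and the cubic part of the last term at $U=0$ is $\frac23R(v,\partial^\mu v)\partial_\mu v$.

\subsection{Scales and norms}

Fix $\beta<1/2$ and an integer $P\ge50$ with $2P\beta\le P-2$. We choose large integers $c_1,\dots,c_5,n$, a small $\delta>0$, and a large $\lambda_0$, in this order. Only $\lambda_0$ depends on $N$ and $p$. Set
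$$\lambda_{j+1}=\lambda_j^{1+\delta},\qquad T_j=\lambda_j^{-2/\delta},\qquad \eta_j=\lambda_j^{-n/2},\qquad K_j=2\lceil\lambda_j^{2c_5}\rceil,$$
so that $T_{j+1}=\lambda_j^{-2}T_j$. Choose frequencies $\nu_j\sim T_j^{-P}$ with $\nu_{j+1}=\sqrt5\Lambda_j\nu_j$ and $\Lambda_j\in\mathbb N$. Thus $\Lambda_j\sim\lambda_j^{2P}$. Put $\epsilon_j=(\nu_jT_j)^{-1/2}$ and $\Gamma_j=\lambda_j^{2c_2+1}$, and define the lengths
$$w_j=\lambda_j^{-c_1}T_j,\quad \ell_j=\lambda_j^{-c_3}w_j,\quad \ell_j'=\lambda_j^{-c_2}\ell_j,\quad h_j=\lambda_j^{-c_2}\ell_j',\quad h_j'=\lambda_j^{-c_4}h_j.$$

When discussing stage $j$, we drop the index, measure lengths in units of $T_j$, and measure wave vectors in units of $\nu_j$. The letter $T$ still denotes the small number $T_j$. In $\Lambda^C$ and $\Gamma^C$ the exponent is absolute. In $\lambda^C$ it may depend on $P$ and the $c_i$, and in $\lambda^{C(n)}$ also on $n$. Multiplicative constants may depend on everything but $j$ and $\lambda_0$. The choices of $n$ and $\delta$ ensure that, for the finitely many exponents used in the construction,
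\begin{equation}\label{order}
\lambda^C\eta^{1/10}\le1,\qquad \lambda^{C(n)}T^{1/10}\le1,\qquad \lambda^{C(n)}\epsilon^{1/2}\le T^{12}.
\end{equation}

Write the points of $\R^{1+d}$ as $(t,x',z)$, with $x'\in\R^{8(c_1+2)}$ and $z\in\R^{n+1}$. All functions depend on $z$ only through $r=|z|$. Then $\Box$ is the wave operator of the Minkowski space $\mathbb M$ of the variables $(t,x',r)$, plus $(n/r)\partial_r$. On $\mathbb M$ we use the Lorentz coordinates
$$X=(\tau,x),\qquad \tau=\sqrt2t+r,\qquad x=(t+\sqrt2r,\,x').$$
Where the first component of $x$ vanishes, $r=-\tau$ and $t=\sqrt2\tau$.

Split the $x'$-space into $c_1+2$ blocks $\R^4\otimes\R^2$. Let $F_j=\R^4\otimes(\cos\frac1{j+1},\sin\frac1{j+1})$, placed in block $j$ modulo $c_1+2$. Define
$$E_j=\R\partial_\tau\oplus F_j,\qquad S_j=B_{E_j^\perp}(w_j)+\sum_{i=j+1}^{j+c_1}B_{F_i}(3T_i),$$
where $B_F(\rho)$ is the ball of radius $\rho$ in $F$. The beams of stage $j$ will be lines thickened by $S_j$. Stage $j$ is constructed on the cone given, in the original units, by
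$$\mathcal D_j=\{|(x',z)|\le T_{j+1}/100-t,\ -1\le t\le T_{j+1}/200\}.$$

All cutoffs are of Gevrey class $2$ at the scale on which they vary. For $1\le\theta\le3$, let
$$\|f\|_\theta=\sum_{l\le k_j}\sum_{i\ge0}\frac{h^l(\theta h')^i}{l!\,i!^2}\sup_{|y|=1}\|\partial_y^{l+i}f\|_{L^\infty}.$$
Here $c_4\le k_j\le k_{j+1}\le k_j+1$, and $k_j\to\infty$ so slowly that the constants depending on $k_j$ below are at most $\lambda_j$. For a Fourier series, we sum the norms of the coefficients with the weights $e^{\theta h'|\xi|}$. These are Banach algebra norms. A derivative, or a factor $|\xi|$, costs $\lambda^C(\theta-\theta')^{-2}$ in passing from $\theta$ to $\theta'<\theta$. We also use the versions based on $L^2$, and $\|\cdot\|^*_\theta$ is the one based on $L^\infty_tL^2(\mathcal D_j)$. Sobolev's inequality costs a number of derivatives which, on $\mathbb M$, is independent of $n$.

We need two comparisons. First, the norm $\|\cdot\|_2$ of stage $j+1$ is at most the norm $\|\cdot\|_1$ of stage $j$; the possible new term $(k_j+1,i)$ is absorbed by the old term $(k_j,i+1)$. Second, where $r\gtrsim\lambda^{-2}$, the norms on $\mathbb M$ and on $\R^{1+d}$ are equivalent \emph{with the same} $\theta$. Indeed, the chain rule bounds a directional derivative of order $m$ on $\R^{1+d}$ by
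$$\sum_{l\le m}\frac{m!}{l!}\binom{m-1}{l-1}(C\lambda^2)^{m-l}\sup_{|y|=1}|\partial_y^lf|,$$
while the weights of orders $m$ and $m-1$ have ratio at most $2(k_j+1)^2h/m^2$.

\subsection{The network of beams}

A \emph{beam} is a null line in $\mathbb M$ with a future-directed wave vector along it. We use one letter for both, and call the $\tau$-component of the vector its frequency. Define four \emph{classes} of frequencies by
$$\omega_1=10^{-3},\quad \omega_2=\sqrt3\,\omega_1,\quad \omega_3=\sqrt5\Lambda-I_3(\omega_2-\omega_1),\quad \omega_4=\sqrt{10}\Lambda-I_4(\omega_2-\omega_1),$$
where $I_3,I_4$ are integers for which $\omega_3,\omega_4\in[\frac12,1]$.

\begin{defn}
The \emph{screens} of stage $j$ are $16\lfloor\lambda^{1/2}\rfloor$ equally spaced points $X_\kappa$ of the $\tau$-axis with $-2\le\tau\le-1$. Each has a class $a$ and a type $(e,e')\in\{e_1,e_2\}^2$, the sixteen combinations occurring cyclically. Through each screen pass two beams $p_1,p_2$ of $E_{j-1}$, its \emph{pumps}, with frequencies $1,\sqrt2$ and with $p_1\cdot p_2=-(1+\sqrt2)\omega_a$.
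\end{defn}

We let the wave vectors of the pumps depend only on the class, and take the twelve spatial directions of $p_1,p_2,p_1+p_2$ uniformly non-proportional. If $s\in E_j$ is null and has the frequency $\omega_a$ of the screen, then $q=p_1+p_2-s$ is null. The projection of $q$ to $E_{j-1}$ does not depend on $s$. The line through the screen in this projected direction will be called its \emph{shadow}.

\begin{lemma}\label{net}
Each pump of stage $j+1$ is the last member of a chain of beams $b_0,\dots,b_I$ in $E_j$, with $I=I_3$ or $I_4$. The beams $b_{i-1},b_i$ meet two further beams $s_i,s_i'$ at a vertex $V_i$, and
$$b_i=b_{i-1}+s_i-s_i'.$$
The times of the $V_i$ increase with $i$ and lie in $[-2/\lambda,-1/\lambda]$. Moreover:
\begin{enumerate}
\item[i)] $s_i'$ has class $1$, $s_i$ has class $2$, and $b_0$ has class $3$ or $4$. These lines have distance $\gtrsim1/\lambda$ from the origin.
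\item[ii)] The directions of $b_i,s_i,s_i'$ are uniformly independent, and the angle between $b_{i-1}$ and $b_i$ is $\sim1/i$ and below $1/100$. Also $\varrho=(b_i\cdot s_i')/(s_i\cdot s_i')\in\mathbb Z+\sqrt2$.
\item[iii)] Among all these lines, the $\tau$-axis, and the shadows of stage $j+1$, any two without a common vertex or screen have distance at least $\Lambda^{-C}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We build the chains one at a time, backwards. Let $b_i$ be given, with frequency $\omega$ and direction $(1,0,0,0)\in F_j$. Give $s_i'$ the direction $(0,1,0,0)$ and $s_i$ the direction $(y_1,y_2,y_3,0)$, where
$$1-y_1=\omega_1/\omega_2-\omega_1(1-y_2)/\omega.$$
Then $b_i+s_i'-s_i$ is null and $\varrho=\omega/(\omega_2(1-y_2))$. Some $y_2\in[0,\frac12]$ therefore gives ii).

Reserve for the vertices separated time windows of length $\sim1/(\lambda\Lambda)$. Fewer than $\Lambda^2$ other lines have been placed. Each makes an angle at least $\Lambda^{-10}$ with $b_i$, or is a parallel pump. We can thus choose $V_i$ in its window at distance $\Lambda^{-C}$ from all of them.

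Now apply a random rotation of $F_j$ fixing the direction of $b_i$. Each of the three new directions is uniformly distributed on a two-sphere of radius $\gtrsim1/i$. With probability $1-o(1)$, each makes an angle at least $\Lambda^{-10}$ with every plane spanned by $V_i$ and another old line. This gives iii) and continues the induction. The last condition in i) only excludes small caps from spheres of radius $\sim1$.
\end{proof}

The beams $s_i,s_i',b_0$ are the \emph{signals}. The beams $b_i$ with $i\ge1$, taken from $V_i$ onwards, are the \emph{probes}. When a signal $s$ reaches the time of a screen of its own class, it emits an \emph{idler}, the future half-line with wave vector $q$. The probes of stage $j-1$, which include the pumps, are the \emph{inherited} beams. We call $(p_1,p_2,s,q)$ and $(b_{i-1},s_i,s_i',b_i)$ \emph{resonant quadruples}.

\begin{lemma}\label{arith}
Let $\xi$ belong to the lattice generated by $b_i,s_i',s_i$, or by $p_1,p_2$ and a signal $s$. If $\xi$ is null, it is an integer multiple of one of the generators, or of the vector completing them to a resonant quadruple. Otherwise $|\xi\cdot\xi|\ge(\Lambda(1+|\xi|))^{-C}$.
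\end{lemma}

\begin{proof}
Let $m_1,m_2,m_3$ be the coefficients of $\xi$. Up to a factor of size $\sim1$, $\xi\cdot\xi$ equals
$$\varrho\,m_1(m_2+m_3)+m_3(m_2-m_1)\quad\text{or}\quad(1+\sqrt2)\omega_am_1m_2+\omega_{a'}m_3(m_1+\sqrt2m_2),$$
where $a,a'$ are the classes of the screen and the signal. Distinct $\omega_a$ are pairwise independent over $\mathbb Q(\sqrt2)$. Separating the rationally independent parts gives the first claim. The second is Liouville's inequality in $\mathbb Q(\sqrt2,\sqrt3,\sqrt5)$.
\end{proof}

In \S\ref{raise} we assign to each signal an amplitude $\phi_s$, constant along its direction and supported within $\Lambda^Cw$ of its line plus $S_j$. Let $\psi_s$ be a cutoff, constant along the same direction, which is $1$ within $\lambda w$ of $\supp\phi_s$ and $0$ beyond $2\lambda w$. Let $\Omega_j$ be the part of $\mathcal D_j$ where $t\ge-20$, or where $\tau-\hat s\cdot x\ge-10/\lambda$ for the unit spatial direction $\hat s$ of some signal. This set contains its causal future in $\mathcal D_j$.

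\begin{lemma}\label{tubes}
The beams can be given closed tubes, within $\Lambda^Cw$ of their lines plus $S_j$ (plus $S_{j-1}$ for inherited beams), with the following properties in $\mathcal D_j$.
\begin{enumerate}
\item[i)] Each tube is forward invariant along its beam, except that the tube of a signal is a cylinder for $\tau\le-3/4$ and narrows there to $\supp\psi_s$.
\item[ii)] A point in three tubes of a resonant quadruple lies in the fourth.
\item[iii)] Tubes meet only near a vertex or a screen. Near a screen, a point lies at most in the two pumps, one signal, and its idler.
\item[iv)] On the tubes $r\sim|\tau|$. We have $r\gtrsim1$ on inherited beams and idlers, $r\gtrsim\lambda^{-1}$ on signals, and $r\gtrsim\lambda^{-2}$ on probes.
\item[v)] The only tubes of earlier stages which meet $\Omega_j$ are the inherited ones, and they do so in $t\ge-20$.
\end{enumerate}
\end{lemma}

\begin{proof}
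The coordinates transverse to the span of a quadruple are constant along its beams, and need no enlargement. In the span, take a parallelepiped $Z$ with edges along three of the beams. Any two of the three cylinders over $Z$ meet exactly in $Z$, so all triple intersections lie in $Z$.

At a screen we use this after projecting to $E_{j-1}$. The edges are along $p_1,p_2,\partial_\tau$, and we enlarge the tubes to the cylinders. The signal needs the same cylinder at all screens of its class, so it is enlarged only once.

At $V_i$, let $W_{i-1}$ bound the incoming radii. Take $Z$ of diameter $CW_{i-1}$, with edges along $b_{i-1},s_i,s_i'$, and enlarge $s_i,s_i'$ from there on. While they cross $Z$, give $b_{i-1}$ and $b_i$ a common tube whose radius grows at the rate of the small angle between them. Then $W_i\le(1+C/i)W_{i-1}$, so $W_I\le\Lambda^Cw$. This bound does not involve the previous stage.

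For iii), project to $E_j$ and to $E_{j-1}$ and use Lemma \ref{net}, with $c_1$ large. In $E_{j-1}$ the signals project to the $\tau$-axis and the idlers to the shadows. Two idlers of one screen do not meet, because their $F_j$-components retrace the paths of their signals at a common speed.

Every vertex lies in the causal past of a screen of stage $j+1$, so it satisfies $|\tau|-|x|\ge\lambda^{-2}$. Hence the signal tubes lie in $\mathcal D_j$ up to their vertices, and the probes have left $\mathcal D_j$ when $\tau\ge-\lambda^{-2}/3$. The idlers move away from $E_j$ at speed $\sim1$. With Lemma \ref{net}, this gives iv).

Finally, at points of $\Omega_j$ with $t\le-20$ and $r\sim|\tau|$, the vector $x/|\tau|$ is within $C\lambda^{-1/2}$ of a unit vector of $F_j$. On the tubes of stage $j-1$, the $F_j$-component of $x$ is at most $4$. On those of stage $m\le j-2$, the vector $x/|\tau|$ is within $\lambda_m^{-1}$ of $F_{m-1}+F_m+F_{m+1}$, which makes an angle $\gtrsim(m+1)^{-2}$ with $F_j$. Together with iv), this proves v).
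\end{proof}

\subsection{Profiles}

\begin{defn}
A \emph{profile} consists of a function $U$ and a formal series $v=\sum_{\xi\ne0}v_\xi(X)e^{i\xi\cdot X/\epsilon^2}$ with $v_{-\xi}=\bar v_\xi$. At each point, only those $\xi$ occur which lie in the lattice generated by the beams whose tubes contain the point.
\end{defn}

By Lemmas \ref{arith} and \ref{tubes}, each null mode is a harmonic of a beam and is supported in its tube. Write $v=\epsilon a+\epsilon^{5/2}\zeta$, where $a$ contains the null modes and $\zeta$ the others. On each beam put
$$a=\eta^\iota r^{-n/2}\alpha.$$
Here $\iota=0$ for inherited beams, $\iota=1$ for the $s_i,s_i'$, and $\iota=2$ for the $b_i$. An idler has the $\iota$ of its signal. The weight $\eta^\iota r^{-n/2}$ is bounded. Where tubes meet it is either $\sim1$ or $O(\eta)$, and we call the beam \emph{strong} or \emph{weak} accordingly. The strong beams are the pumps at a screen and $s_i,s_i'$ at $V_i$.

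Let $Q'$ be $Q$ with each derivative of a mode replaced by the factor $i\xi$. We multiply the null modes of $\mathcal E$ by $\epsilon\eta^{-\iota}r^{n/2}/2i$, and the other nonzero modes by $\epsilon^{3/2}$. The null, non-null and mean parts of $\mathcal E$ then become
\begin{equation}\label{split}
\mathcal P(U,\alpha),\qquad-(\xi\cdot\xi)\zeta_\xi,\qquad\Box U+H_0(U,0)Q(U,U)+\mathcal F(U,\alpha),
\end{equation}
up to remainders. With all coefficients evaluated at $(U,0)$,
\begin{align*}
\mathcal P_\xi&=\xi\cdot\partial\alpha_\xi+\tfrac12H_1(\xi\cdot\partial U\otimes\alpha_\xi)+\tfrac1{2i}\eta^{-\iota}r^{n/2}\,[\partial_vH_2\,a\,Q'(a,a)]_\xi,\\
\mathcal F&=[\partial_vH_1\,a\,Q'(U,a)+\tfrac12\partial_v^2H_2\,a\,a\,Q'(a,a)]_0.
\end{align*}
The cubic term has no mean, since three null vectors with sum zero are parallel. Each remainder is $\epsilon^{1/2}$ times an analytic expression in $U,\alpha,\zeta$ with at most two derivatives or factors $\xi$. It contains $a$ or $\zeta$ as a factor, and its coefficients are $O(\lambda^{C(n)})$.

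Give each beam a phase in $\{1,i\}$, so that the product of the phases in each resonant quadruple is imaginary. Signals get the phase $1$, and idlers and probes are assigned in turn. We call $\alpha$ \emph{real} if it has only first harmonics, each equal to the phase of its beam times a real vector. In general we write $\alpha=\alpha^{\rm r}+\alpha^{\rm c}$, where $\alpha^{\rm r}$ is real and $\alpha^{\rm c}$ collects the imaginary parts and the higher harmonics.

\begin{lemma}\label{real}
If $\alpha$ is real, then $\mathcal P(U,\alpha)$ is real and $\mathcal F(U,\alpha)=0$ for every $U$, and the cubic terms of $\mathcal P$ come only from resonant quadruples.
\end{lemma}

\begin{proof}
Four null modes with sum zero belong to one beam, or have the form $\xi,-\xi,\xi',-\xi'$, or form a resonant quadruple. In the first case $Q'=0$. In the second, the terms cancel under $\xi\mapsto-\xi$, because $a_\xi\otimes\bar a_\xi$ is symmetric. The first term of $\mathcal F$ cancels in the same way. In the third case, the choice of phases makes the contribution to $\mathcal P$ real. It makes the contribution to $\mathcal F$ imaginary, so that it cancels with its conjugate.
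\end{proof}

At $U=0$, three distinct null modes $\xi_1,\xi_2,\xi_3$ with null sum contribute to $\mathcal P$, apart from the weight,
\begin{equation}\label{cubic}
-i\big[(\xi_2\cdot\xi_3)R(a_3,a_1)a_2+(\xi_1\cdot\xi_3)R(a_3,a_2)a_1\big].
\end{equation}
This follows from the Bianchi identity and $\sum_{l<m}\xi_l\cdot\xi_m=0$.

\section{Formation of the singularity}

The \emph{model system} is $\mathcal P(0,\alpha)=0$, with the cubic terms containing two or more weak factors discarded. The discarded terms have coefficients $O(\eta^2)$.

Let $\varphi(y)=e^{-1/(1-y^2)}$ for $|y|<1$, and $\varphi=0$ otherwise. Suppressing phases, the \emph{ideal pumps} of a screen of type $(e,e')$ are
\begin{equation}\label{pumps}
\alpha_{p_1}=\Gamma\ell^{-1}\varphi\big(p_1\cdot(X-X_\kappa)/\ell\big)\psi_1e,\qquad\alpha_{p_2}=\psi_2e'.
\end{equation}
Here $\psi_i$ is constant along $p_i$ and is a product of cutoffs on $E_{j-1}$ and $E_{j-1}^\perp$. It equals $1$ within $w_{j-1}$ of the line plus $S_{j-1}$, and $0$ beyond $3w_{j-1}$. The \emph{slab} of the screen is $\{|p_1\cdot(X-X_\kappa)|\le2\ell\}$.

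\subsection{Amplification}

Let $g$ be the first harmonic of a signal $s$ of class $a$, and let $g_\kappa=i\bar\alpha_q$ for its idlers. By (\ref{cubic}), the model with ideal pumps and with sources is
\begin{equation}\label{amp}
s\cdot\partial g=\sum_\kappa\mu_\kappa J_\kappa g_\kappa+f,\qquad q\cdot\partial g_\kappa=\mu_\kappa J_\kappa^Tg+f_\kappa,
\end{equation}
where
$$\mu_\kappa=\Gamma\ell^{-1}\varphi\psi_1\psi_2r^{-n},\qquad J_\kappa=\omega_a\big(R(\cdot,e)e'+\sqrt2R(\cdot,e')e\big).$$
The kernels of $J_\kappa^T$ for the four types intersect exactly in $\mathcal N$. The forward evolution of (\ref{amp}) grows exponentially in $\Gamma$, so we solve for $g$ backwards.

\begin{lemma}\label{ode}
Let $0\le\mu\le\Gamma$ be smooth and unimodal on $[-2,2]$, with $\mu(\pm2)=0$ and $\Gamma\ge2$. Let $\xi\in\R$, and suppose that
$$g_1'=i\xi g_1+\mu g_2+f_1,\qquad g_2'=-i\xi g_2+\mu g_1+f_2.$$
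Then $S=\sup|g|$ and $D=|g_1(2)|+|g_2(-2)|+\|f\|_{L^1}$ satisfy $S\le\Gamma^CD$.
\end{lemma}

\begin{proof}
We may assume $\xi\ge0$. Since $(|g_1|^2-|g_2|^2)'=O(S|f|)$, we have $|g(\pm2)|^2\le CD(D+S)$. The function $e=\xi|g|^2-2\mu\operatorname{Im}(g_1\bar g_2)$ satisfies
$$e\ge(\xi-\mu)|g|^2,\qquad|e'|\le|\mu'||g|^2+C(\xi+\mu)S|f|.$$
Fix a small $c>0$. On the outer intervals where $\mu\le\xi-c/\Gamma$, the integral of $|\mu'|/(\xi-\mu)$ is $O(\log\Gamma)$. Gronwall's inequality gives $|g|^2\le\Gamma^CD(D+S)$ there.

On the remaining interval, $m=2\operatorname{Re}(g_1\bar g_2)$ satisfies
$$m'\ge2(\mu-\xi)|g|^2-CS|f|\ge-2cS^2/\Gamma-CS|f|.$$
Integrating from both ends gives $|m|\le\Gamma^CD(D+S)+8cS^2/\Gamma$. Finally, $(|g|^2)'=2\mu m+O(S|f|)$. Hence $S^2\le\Gamma^CD(D+S)+64cS^2$.
\end{proof}

\begin{prop}\label{stack}
For sources supported in the slabs, (\ref{amp}) has a unique $L^2$ solution with $g=0$ after the last slab and $g_\kappa=0$ before its own slab. With norms taken over the slabs,
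\begin{equation}\label{fine}
\sum_{l\le k}h^l\|\partial^l(g,g_\kappa)\|_{L^2}\le C_k\Gamma^C\ell\sum_{l\le k}h^l\|\partial^l(f,f_\kappa)\|_{L^2}.
\end{equation}
\end{prop}

\begin{proof}
Take $\ell$ as the unit of length. In one slab, the singular value decomposition of $J_\kappa$ splits the system into free transport equations and coupled scalar pairs. If the factor $\psi_1\psi_2r^{-n}$ is frozen, a tangential Fourier transform and a rescaling reduce each pair to Lemma \ref{ode}. We remove the freezing by a tangential partition of unity at scale $\sqrt{w/\ell}$. The errors are $\Gamma^C\sqrt{\ell/w}$, and are absorbed because $c_3\gg c_2$. The estimate is uniform when $\mu_\kappa$ is multiplied by a number in $[0,1]$, so the method of continuity gives existence.

Without sources, $s\cdot\partial|g|^2=q\cdot\partial|g_\kappa|^2$ in the slab. The flux of $g$ before a slab is therefore at most its flux after it, and the losses in different slabs add rather than multiply. This proves (\ref{fine}) for $k=0$. The slabs of one class are parallel, and tangential derivatives of $\mu_\kappa$ are $O(\Gamma\ell/w)$. Hence tangential derivatives obey (\ref{fine}) as well.

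For normal derivatives, put $\rho=\ell/h$. The form of $\varphi$ gives $|\partial^l\mu|\le C_l\rho^l(\mu+\rho)$. For a scalar pair with compact support in the normal variable,
$$\|g_1'-\mu g_2\|^2+\|g_2'-\mu g_1\|^2=\|g'\|^2+\|\mu g\|^2+2\int\mu'\operatorname{Re}(g_1\bar g_2),$$
and $|\mu'|\le\frac12\mu^2+C\rho^2$. Apply this to a derivative $\partial^lg$, cut off where $\mu=0$. We find that $\|\partial^lg'\|+\|\mu\partial^lg\|$ is at most a constant times
$$\|\partial_{\rm tan}\partial^lg\|+\rho\|\partial^lg\|+\|\partial^lf\|+\sum_{m\ge1}\rho^m\|(\mu+\rho)\partial^{l-m}g\|.$$
Induction on the total order, and then on the number of normal derivatives, completes the proof.
\end{proof}

A family of functions indexed by the stages is \emph{tame} if, for each $l$ and all large $j$, its derivatives of order $l$ are at most $\lambda^{C(n)}h^{-l}$, with an exponent independent of $l$. It is \emph{negligible} on a set if each of its derivatives is $O(\lambda^{-A})$ there for every $A$, as $j\to\infty$. For Fourier series we allow polynomial weights in $\xi$.

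\begin{lemma}\label{absorb}
\textup{i)} Suppose the sources in Proposition \ref{stack} are tame, and negligible outside a union $Y$ of lines parallel to $s$. Then $g$, and $g_\kappa$ in its slab, are negligible at distance $w$ from $Y$.

\textup{ii)} Let a tame pair solve (\ref{amp}) with negligible sources across $\lambda^{1/4}$ consecutive screens. Suppose each $g_\kappa$ is negligible before its slab, and $g$ is negligible beyond distance $O(w)$ from $\supp\phi_s$. Then the $\mathcal N^\perp$-component of $g$ is negligible on entering these screens.
\end{lemma}

\begin{proof}
i) Multiply by nested cutoffs which are constant along $s$ and vary at scale $w$. By (\ref{fine}), each one gains the factor $\Gamma^C\ell/w\le\lambda^{-1}$.

ii) Where $g$ is not negligible in a slab, we have $\psi_1\psi_2=1$, by the definition of $S_{j-1}$. In the middle of the slab we then have $\mu_\kappa\gtrsim\Gamma/\ell=\lambda/h$. There each member of a coupled pair is $\mu_\kappa^{-1}$ times a derivative of the other, up to a negligible error. Iterating this and using tameness, we see that the coupled pairs are negligible in the middle. A cutoff and Proposition \ref{stack} show that they are negligible before it as well.

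Traced backwards through a slab, $g$ is thus projected orthogonally onto $\ker J_\kappa^T$, up to a negligible error. The product of the four projections has norm less than $1$ on $\mathcal N^\perp$, and it is applied $\gtrsim\lambda^{1/4}$ times.
\end{proof}

\subsection{Raising the frequency}\label{raise}

\begin{prop}\label{design}
There are real amplitudes $\phi_s$ with $\|\phi_s\|_3\le\lambda^C$ and the following property. If the signals leave the screens with these amplitudes, then in the model system the last probes are the ideal pumps of stage $j+1$, up to an error of norm $\lambda^C\eta^2$.
\end{prop}

\begin{proof}
The normalizations of a pump in stages $j$ and $j+1$ differ by the factor $\epsilon_j/\epsilon_{j+1}\sim\lambda^{P-1}$, so the desired amplitude $\phi$ has size $\lambda^C$. The variables of $E_j^\perp$ are parameters. In these we give $s_i,s_i'$ a cutoff equal to $1$ on $\supp\phi$ and supported within $O(w)$ of $S_j$.

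Label the lines parallel to $b_I$ by their position $y\in F_j$ at $\tau=0$. Label those parallel to $b_{i-1}$ so that they meet the lines parallel to $b_i$ with the same label on the hyperplane $\rho:=-s_i'\cdot(X-V_i)=0$. Each step distorts distances by $1+O(1/i)$. The distortion at $V_i$ is therefore $O((I/i)^C)$. Let $\Sigma$ be the set of labels of $\supp\phi$.

Let $\phi_{s_i}$ be a cutoff which, on this hyperplane, equals $1$ for labels within $w_{j+1}$ of $\Sigma$ and $0$ beyond $2w_{j+1}$. Let $\phi_{s_i'}$ be a multiple of $\varphi(\rho/\ell')$, cut off at radius $O((I/i)^Cw)$ so as to be unchanged on $\supp\phi_{s_i}$. If $\phi$ points along $e_1$, we let these two amplitudes point along $e_2$, and conversely.

By (\ref{cubic}), the two beams $b_{i-1},b_i$ are coupled by the symmetric operator $R(\cdot,e_2)e_2$ or $R(\cdot,e_1)e_1$, and their total flux is conserved. Normalize their amplitudes $g_-,g_+$ so that the flux is the squared $L^2(dy)$ norm. By (\ref{plane}), the components along $\phi$ satisfy
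\begin{equation}\label{rot}
\partial_\rho g_-=-\mu g_+,\qquad(\partial_\rho+\mathbf v\cdot\partial_y)g_+=\mu g_-,\qquad|\mathbf v|\le\Lambda^C.
\end{equation}
Choose the multiple so that, where the cutoffs equal $1$, $\mu=\mu_0(\rho)(r/r(V_i))^{-n}$ with $\int\mu_0=\pi/2$. If $\mathbf v$ were zero and $r$ constant, the map $\mathcal T_i$ from incoming $g_-$ to outgoing $g_+$ would be the identity.

Use the norms $\|\exp((\vartheta\ell_{j+1}|D_y|)^{1/2})g\|_{L^2}$ with $\vartheta$ small. For constant $r$, the evolution (\ref{rot}) is a unitary Fourier multiplier, and $\mathcal T_i-1=O(\Lambda^C\ell'|D_y|)$. The variation of $r$ adds an operator of norm $O(\Lambda^Cw)$. Since $c_1,c_2$ are large, $\|\mathcal T_i\|\le1+1/I$. After a fixed decrease of $\vartheta$, also $\|\mathcal T_i-1\|\le C/(\lambda I)$.

Hence $\mathcal S=1-\mathcal T_I\cdots\mathcal T_1$ has norm $O(1/\lambda)$ after such a decrease. Take $\phi_{b_0}=\sum_{l<n}\mathcal S^l\phi$. The output is $\phi-\mathcal S^n\phi$. Supports move by at most $n\Lambda^C\ell'\ll w_{j+1}$, so they stay where the cutoffs equal $1$.
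\end{proof}

\subsection{The inductive step}

Let $\chi_j(t)$ increase from $0$ to $1$ on $[-20,-10]$. We say that a profile $(U^{j-1},v^{j-1})$ satisfies $(\mathrm H_j)$ if the following hold on $\Omega_j$, in the norm $\|\cdot\|_2$ of stage $j$:
\begin{enumerate}
\item[a)] $\|\partial U^{j-1}\|\le T\sum_{m<j}T_m^4$.
\item[b)] The inherited amplitudes satisfy $\|\alpha\|\le\lambda^C$ and $\|\alpha^{\rm c}\|+\|\zeta\|\le T^{10}$. The pumps differ from (\ref{pumps}) by an error $\varepsilon$ with $\|\varepsilon\|\le\eta^{1/2}$.
\item[c)] The three normalized parts of $\chi_j\mathcal E(U^{j-1},v^{j-1})$ have norm at most $T^{12}$.
\end{enumerate}
By Lemma \ref{real}, a small constant $U^0$ together with the ideal pumps of stage $1$ satisfies $(\mathrm H_1)$.

The signals travel for a time $1/T$ before reaching the screens, and over this time the effect of $U^{j-1}$ is not small enough to be treated as an error. We therefore add to the model the $H_1$-term of $\mathcal P(U^{j-1},\cdot)$ for the signals, multiplied by a cutoff which is $1$ for $\tau\le-5$ and $0$ for $\tau\ge-4$.

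Let $\alpha^0$ be the solution of the model with ideal pumps in which the signals leave the screens as $\phi_s$, while idlers and probes start from zero. It is real. Let $L$ be the linearization of the model at $\alpha^0$.

\begin{prop}\label{inverse}
We have $\|\alpha^0\|_2\le\lambda^C$, with $C$ independent of $c_5$. The operator $L$ has a right inverse which preserves tubes and real amplitudes, and satisfies
$$\|L^{-1}f\|_{\theta'}\le\big(\lambda/(\theta-\theta')\big)^C\|f\|_\theta$$
for $f$ supported in $\tau\ge-20$. For general $f$ there is an additional factor $T^{-1}$. If $f$ is supported in $\tau\le-3/4$, then $L^{-1}f$ vanishes on all probes of stage $j$.
\end{prop}

\begin{proof}
Let $\mathcal I_+$ and $\mathcal I_-$ be the forward and backward inverses of $\xi\cdot\partial$. We use $\mathcal I_+$ for all beams except the signals. For these we use
\begin{equation}\label{bc}
\mathcal I_+\Theta+\mathcal I_-(1-\Theta),\qquad\Theta=\chi^1+\psi_s(\chi^0-\chi^1)\pi.
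\end{equation}
Here $\chi^0(\tau)$ and $\chi^1(\tau)$ increase from $0$ to $1$ on $[-4,-3]$ and $[-\frac23,-\frac12]$, respectively. The map $\pi$ is the projection onto $\mathcal N$ on the first harmonic, and the identity on the higher ones.

The operator $L$ is triangular. By Lemma \ref{real} and (\ref{cubic}), higher harmonics are transported freely. When two strong beams cross, their imaginary parts are transported freely and only force the real parts. Perturbations of strong beams act as sources for the weak ones. We thus solve in turn for the inherited beams, the signals and idlers at the screens, the strong beams at the vertices, the chains, and the crossings at the next screens. After subtracting free solutions, only two coupled problems remain, each with sources in its slabs.

The first is (\ref{amp}), to which (\ref{fine}) applies. The second is the forward problem along a chain. It conserves flux through the hyperplanes $\rho=\mathrm{const}$, so there is no growth from one vertex to the next. The derivatives of order $l$ of the coupling have $L^1_\rho L^\infty$ norm at most $C_l\ell'^{-l}$. Each derivative of the solution therefore costs at most $\Lambda^C/\ell'\le1/h$, and we obtain (\ref{fine}) with the constant $C_k\lambda^C$.

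In either problem, apply this estimate with $k=k_j$ to all derivatives $\partial_y^i$, and sum with the weights $(\theta h')^i/i!^2$. Each commutator contains a factor $\lambda^Ch'$ with $C$ independent of $c_4$, so it is absorbed. Sobolev's inequality on $\mathbb M$ gives the stated bound. In $\tau\le-4$ the signals are solved backwards by a Neumann series, which converges by a). The same estimates bound $\alpha^0$.

If $f$ is supported in $\tau\le-3/4$, then (\ref{bc}) shows that the first harmonics of the signals lie in $\mathcal N$ for $\tau\ge-1/2$. Since $\alpha^0$ has values in $\Pi$ at the vertices, these perturbations do not enter (\ref{cubic}). No probe is excited.
\end{proof}

The last assertion is what keeps errors from accumulating: to first order, the new pumps do not depend on the errors of the old ones.

\begin{prop}\label{step}
Assume $(\mathrm H_j)$ and $|U^{j-1}(0)|\le T$. Then there is a profile $(U^j,v^j)$ on $\mathcal D_j$ which satisfies $(\mathrm H_{j+1})$, depends continuously on the old one, and agrees with it outside $\Omega_j$. Its amplitudes are within $1$ of $\alpha^0$ on the pumps and the new beams, and $\|U^j-U^{j-1}\|_1\le T^5$. Where $\chi_1=1$,
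\begin{equation}\label{res}
\mathcal E(U^j,v^j)=(1-\chi_j)\mathcal E(U^{j-1},v^{j-1})+\mathcal E_j,\qquad\|\mathcal E_j\|_1\le e^{-K}.
\end{equation}
\end{prop}

\begin{proof}
Add to the old profile the new beams of $\alpha^0$ and a correction $W=(\alpha',\zeta',U')$. Let $L_0$ be the linearization of $\Box U+H_0(U,0)Q(U,U)$ at $U^{j-1}$. By a), its lower order coefficients are small multiples of $T$ and $T^2$, and the time interval has length $O(1/T)$. The energy inequality in $\mathcal D_j$ and a Neumann series give a forward inverse with $\|L_0^{-1}\chi_1f\|^*_\theta\le CT^{-2}\|f\|^*_\theta$.

Put $\mathcal LW=(L\alpha',-(\xi\cdot\xi)\zeta'_\xi,L_0U')$. Write (\ref{res}) with $\mathcal E_j=0$ as $\mathcal LW+\mathcal R(W)=0$. We multiply the mean part of $\mathcal R$ by $\chi_1$, so that it vanishes near the bottom of $\mathcal D_j$, and set $\Psi=-\mathcal L^{-1}\mathcal R$. This map preserves tubes and support in $\Omega_j$. Let $\mathcal B_\theta$ be the ball
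$$\|\alpha'^{\rm r}\|_\theta\le\eta^{1/3},\quad\|\alpha'^{\rm c}\|_\theta\le\eta^{-1/6}T^{10},\quad\|\zeta'\|_\theta\le T^{11},\quad\|U'\|^*_\theta\le T^6.$$
We claim that $\Psi$ maps $\mathcal B_\theta$ into $\lambda^{-1}\mathcal B_{\theta-1/K}$. Since $K\le\lambda^C$, the derivatives lost cost $\lambda^C$ on $\mathbb M$ and $\lambda^{C(n)}$ on $\R^{1+d}$.

The null part of $\mathcal R$ consists of four kinds of terms.
\begin{enumerate}
\item[1)] Terms of the model which are linear in $\varepsilon$. They are supported at the screens. Their parts $(\cdot)^{\rm r}$ and $(\cdot)^{\rm c}$ are at most $\lambda^C\eta^{1/2}$ and $\lambda^CT^{10}$.
\item[2)] Terms at least quadratic in $(\varepsilon,\alpha')$, the discarded cubic terms, and the terms due to $U\ne0$ in $\tau\ge-20$, where $U=O(T)$. Their size is $\lambda^C\eta^{2/3}$, and their Lipschitz constant in the amplitudes is $\lambda^C\eta^{1/3}$. They are real on real amplitudes, so their part $(\cdot)^{\rm c}$ is at most $\lambda^C\eta^{1/6}T^{10}$.
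\item[3)] The change which $U'$ causes in the $H_1$-term at earlier times. Its two parts are at most $\lambda^{C(n)}T^6$ and $\lambda^{C(n)}T^{16}$.
\item[4)] The remainders in (\ref{split}) and the old residual, which are $O(T^{12})$.
\end{enumerate}
Proposition \ref{inverse} and (\ref{order}) give the claim for $\alpha'$. The non-null part of $\mathcal R$ is $O(T^{12})$, and Lemma \ref{arith} gives the claim for $\zeta'$.

In the mean part, $\mathcal F$ vanishes on real amplitudes, so it is at most $\lambda^{C(n)}T^{10}$. The remainders and the terms quadratic in $U'$ are smaller. These bounds hold in $\|\cdot\|^*$, because on the signals the factor $r^{-n/2}$ in $a$ compensates for the volume element $r^n\,dr$. After $L_0^{-1}$ we get $\lambda^{C(n)}T^8$, and the claim is proved.

Complexifying real and imaginary parts separately makes $\Psi$ holomorphic, with the same estimates. By Cauchy's inequality it has Lipschitz constant $O(1/\lambda)$ on half the ball. The iterates $W^A=\Psi^A(0)$ therefore satisfy
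\begin{equation}\label{iter}
W^{A+1}-W^A\in(C/\lambda)^A\,\mathcal B_{2-(A+1)/K}\qquad(A\le K/2).
\end{equation}
We take $W=W^{K/2}$. The residual is $\mathcal L(W-\Psi W)$, which gives (\ref{res}). Sobolev's inequality bounds $U'$ and $\partial U'$ by $T^5$. This gives a) and c) of $(\mathrm H_{j+1})$.

By the last assertion of Proposition \ref{inverse}, the terms 1) do not reach the probes. On the probes we therefore have
$$\|\alpha'\|\le\lambda^C\eta^{2/3},\qquad\|\alpha'^{\rm c}\|\le\lambda^C\eta^{1/6}T^{10}.$$
The change of units costs $\lambda^C$, while $\eta_{j+1}=\eta^{1+\delta}$ and $T_{j+1}=\lambda^{-2}T$. Together with Proposition \ref{design} and (\ref{order}), this gives b).
\end{proof}

The condition $|U^{j-1}(0)|\le T_j$ is met by choosing the constant $U^0$. Let $O_1=\{|U^0|<T_1\}$, and let $O_{j+1}$ be the set of $U^0\in O_j$ for which $|U^j(0)|<T_{j+1}$. On $\partial O_j$ we have $|U^{j-1}(0)|=T_j$ and $|U^j(0)-U^{j-1}(0)|\le T_j^5$. By homotopy and excision, $U^0\mapsto U^j(0)$ has degree one at $0$ on $O_{j+1}$. The compact sets $\bar O_j$ are thus nested and nonempty, and we fix $U^0$ in their intersection.

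\subsection{Smoothness of the data}

\begin{prop}\label{seeds}
The differences $U^j-U^{j-1}$ and $v^j-v^{j-1}$ are negligible in $t\le-20$.
\end{prop}

\begin{proof}
By (\ref{iter}), it suffices to study $W^A$ for each fixed $A$. An application of $\Psi$ can put a beam on new lines in only two ways: through the couplings (\ref{amp}) and (\ref{rot}), or through a point where the other three beams of a resonant quadruple are present.

We first show that the pumps $p_1$ stay thin. For $i\ge I/2$, the labels in Proposition \ref{design} have bounded distortion. We claim that in $W^A$, for $i\ge I/2+A$, the following hold in $E_j$. The beams $s_i,s_i'$ lie within $C_A\lambda w$ of their lines after the screens, and the labels of $b_i$ lie within $3w_{j+1}+C_A\lambda w/\Lambda$ of $\Sigma$.

Indeed, the signals leave the screens inside $\supp\psi_s$, and the coupling (\ref{rot}) only involves labels within $3w_{j+1}$ of $\Sigma$. By induction, the triple intersections lie within $C_A\lambda w$ of $V_i$. There the labels with respect to $b_{i-1}$ and $b_i$ differ by at most $C_A\lambda w/\Lambda$. This proves the claim.

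Now $\lambda w/\Lambda\ll w_{j+1}$. Shifting the index, we conclude that at every stage all inherited modes involving a pump $p_1$ are negligible beyond distance $O(w)$ from its slab.

Next we prove two statements about $\alpha^0+W^A$, modulo negligible functions and for $\tau\le-1/2$.
\begin{enumerate}
\item[i)] Modes involving $p_1$ lie within $C_Aw$ of its slab. Each signal lies within $C_Aw$ of $\supp\phi_s$, and its idlers lie on lines through the intersections of these sets.
\item[ii)] All modes involving a signal or an idler vanish before the last $(A+1)\lceil\lambda^{1/4}\rceil$ screens.
\end{enumerate}
All functions concerned are tame, because $k_j\to\infty$. For $A=0$ the statements follow from Lemma \ref{absorb}.

Assume them for $A$. A new source for a signal or an idler contains the other one and $p_1$. A new source for $p_1$ contains a signal and its idler. As $s$ and $q$ are transverse to each other and to the slab, the distances in i) grow by a constant factor. By Lemma \ref{absorb} i), solving (\ref{amp}) adds at most $w$. This gives i).

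In particular, the sources of a signal lie where $\psi_s=\chi^0=1$. By (\ref{bc}), its $\mathcal N$-component and higher harmonics are solved forwards, and vanish before the sources. Lemma \ref{absorb} ii) removes the remaining component after $\lambda^{1/4}$ further screens, and Proposition \ref{stack} then removes the earlier idlers. This gives ii).

For fixed $A$ and large $j$, there are more than $(A+1)\lceil\lambda^{1/4}\rceil$ screens. The signals are therefore negligible in $\tau\le-3$. In $t\le-20$ they are the only source of $U'$, which is then negligible by the energy inequality.
\end{proof}

\subsection{The exact solution}

The direct energy estimate for (\ref{E}) grows at the rate $1/\epsilon$, which is far too large for the residual (\ref{res}). The null form reduces this rate to a power of $\lambda$.

\begin{lemma}\label{energy}
On $[t_0,t_1]\times\R^d$, with $t_1-t_0\le C$, suppose that $U$ and the constant $A$ are small, $\gamma\ge2$, and
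$$|v|\le A,\quad|\partial v|\le\gamma/A,\quad|\Box v|\le\gamma^2/A,\quad|\partial U|\le\gamma,\quad|\partial^2U|\le\gamma^2.$$
Then the backward propagator of the linearization of $\mathcal E$ in $v$ has norm at most $(\gamma/A)^Ce^{C\gamma}$ on $H^1\times L^2$.
\end{lemma}

\begin{proof}
The linearized equation is $\Box g+B\cdot\partial g+Vg=f$, with $B=O(\gamma)$ and $V=O(\gamma^2/A^2)$. We claim that both $V$ and $\partial\cdot B$ have the form $\Box F+V_1$, where
$$F=O(A^2),\quad\partial F=O(\gamma),\quad V_1=O(\gamma^2/A),\quad V_1=\partial\cdot Z+O(\gamma^2),\quad Z=O(A\gamma).$$
To see this, expand the coefficients in $v$ and use
\begin{align*}
2Q(v^a,v^b)&=\Box(v^av^b)+O(\gamma^2),\\
2v^cQ(v^a,v^b)&=Q(v^cv^a,v^b)+Q(v^cv^b,v^a)-Q(v^av^b,v^c),\\
Q(vv,v)&=\partial\cdot(vv\,\partial v)+O(\gamma^2),\qquad Q(U,v)=\partial\cdot(v\,\partial U)+O(\gamma^2).
\end{align*}
The terms $O(v^2)Q(v,v)$ and $O(v)Q(U,v)$ are $O(\gamma^2)$.

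Let $g$ have zero data at $t_1$. Let $\|\cdot\|$ be the space-time $L^2$ norm after multiplication by $e^{C_*\gamma t}$, with $C_*$ a large constant. We have $(\Box F)g=\Box(Fg)-2\partial F\cdot\partial g-F\Box g$, and we use the equation in the last term. This gives
$$\Box((1+F)g)=O(|f|+\gamma|\partial g|+\gamma^2A^{-1}|g|).$$
The weighted energy inequality yields $A\gamma\|\partial g\|\le C(\|f\|+\gamma^2\|g\|)$.

Next write $V-\partial\cdot B=\Box F'+\partial\cdot Z+O(\gamma^2)$, and use
$$(\Box F')g=-\Box(F'g)+2\partial\cdot(\partial F'\,g)+F'\Box g.$$
We obtain
$$\Box((1-F')g)=\partial\cdot O(\gamma|g|)+O(|f|+A\gamma|\partial g|+\gamma^2|g|).$$
In the weighted norm, $\Box^{-1}\partial$ and $\Box^{-1}$ are bounded by $C/(C_*\gamma)$ and $C/(C_*\gamma)^2$. Hence
$$C_*^2\gamma^2\|g\|\le C(\|f\|+C_*\gamma^2\|g\|+A\gamma\|\partial g\|).$$
For large $C_*$, the two inequalities give $\gamma^2\|g\|+A\gamma\|\partial g\|\le C\|f\|$. The equation now bounds $\|\Box g\|$, and hence the energy at each time. Nonzero data are removed by subtracting a free wave.
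\end{proof}

\begin{thm}\label{main}
Let $0<\beta<1/2$. There is an integer $d_0$, depending only on $\beta$, with the following property. Let $d\ge d_0$, let $N$ be a real-analytic Riemannian manifold, let $p\in N$ be a point where the curvature is not zero, and let $\mathcal O$ be a neighborhood of $p$. Then, for some $T_*>0$, there is a smooth wave map
$$u:\{(t,x)\in\R^{1+d}:\ |x|\le-t,\ -T_*\le t<0\}\to\mathcal O$$
such that
\begin{enumerate}
\item[i)] $u$ extends to a $C^\beta$ map on the closed cone, with $u(0)=p$;
\item[ii)] $|du|$ is unbounded near the origin.
\end{enumerate}
In particular, there are smooth data, equal to $(p,0)$ outside a compact set, which have no global smooth solution.
\end{thm}

\begin{proof}
By adding dummy variables, we may take $d=d_0=8(c_1+2)+n+1$. We now regard the series $v^j$ as functions. In $t<0$, let $\vartheta_j$ be a cutoff at scale $T_{j+1}$ which equals $1$ on the light cone and is supported in $\mathcal D_j$. Put
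\begin{gather*}
U=U^0+\sum_j\vartheta_j(U^j-U^{j-1}),\qquad v=\vartheta_1v^0+\sum_j\vartheta_j(v^j-v^{j-1}),\\
F=\sum_j\vartheta_j(1-\chi_{j+1})\mathcal E_j.
\end{gather*}
Since $\nu_j$ is bounded by a fixed power of $\lambda_j$, Proposition \ref{seeds} shows that these sums converge smoothly for $t<0$. By (\ref{res}), $\mathcal E(U,v)=F$ in the cone for $t\ge-10T_1$. The function $U$ is Lipschitz, and $U(0)=0$.

Let $\mathcal J_j=[-20T_j,-20T_{j+1}]$, with $j$ large. On this interval only $v^{j-1}$ and $v^j$ contribute to $v$, up to negligible terms. In the units of stage $j$, they are at most $\lambda^C\epsilon$ and their gradients are at most $\lambda^C/\epsilon$. Since they solve (\ref{E}) up to small errors, their d'Alembertians are also at most $\lambda^C/\epsilon$. These bounds survive the cutoffs. They come from the size of $\alpha^0$, so $C$ does not depend on $c_5$. Lemma \ref{energy} therefore applies on $\mathcal J_j$ with $\gamma=\lambda_j^{c_5}$, if $c_5$ is large.

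Solve
$$\mathcal E(U,v+g)-\mathcal E(U,v)=-F$$
backwards on $\R^d$, with zero data at $t=-20T_m$. On $\mathcal J_j$, each derivative of the coefficients is bounded by a power of $\lambda_j$. Each Sobolev norm of $F$ is at most such a power times $e^{-K_{j-1}}$, and $K_{j-1}\ge\lambda_j^{3c_5/2}$. Differentiating the equation and applying the lemma successively, we find
$$\|(g,\partial_tg)\|_{H^{k+1}\times H^k}\le\exp(C_k\lambda_j^{c_5}-K_{j-1})\quad\text{on }\mathcal J_j,\quad j_0\le j<m.$$
Indeed, for one fixed $k>d+2$ the nonlinear terms are quadratic in this small quantity. A continuity argument then proves the bound, with $j_0$ independent of $m$. For larger $k$ the equation is linear in the highest derivatives, and the bound follows by induction.

A subsequence converges as $m\to\infty$. The limit $g$ is smooth and vanishes to infinite order at $t=0$, and $u=\exp_U(v+g)$ is a wave map in the cone.

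In the original units, the $C^\beta$ norm of $v$ on $\mathcal J_j$ is at most $\lambda_j^C\epsilon_j\nu_j^\beta\le T_j^{1/4}$. This proves i), and the image lies in $\mathcal O$ if $T_*$ is small. Shortly before its screen, a pump $p_2$ of stage $j$ lies inside the cone and meets no other tube of that stage. There $\sup|du|\gtrsim\epsilon_j\nu_j\to\infty$, which is ii).

Finally, extend the data at $t=-T_*$ from the closed ball to $\R^d$, with compact support in the chart at $p$. By finite speed of propagation, a global smooth solution would equal $u$ in the cone, contrary to ii).
\end{proof}

\section{Examples of targets}

Fix one value of $\beta$, say $1/4$, and let $d\ge d_0$.

\subsection{Complete manifolds}

If $N$ is complete and flat, wave maps lift to solutions of the linear wave equation on the universal cover. Theorem \ref{main} thus shows that a complete real-analytic manifold is globally regular in dimension $d$ if and only if it is flat. Homogeneous Riemannian manifolds are complete and analytic, so this applies to all of them. It covers every non-flat symmetric space, of compact or noncompact type, and all quotients of such spaces.

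\subsection{Euler-Poincar\'e equations}

Let $G$ be a connected Lie group with a right-invariant metric, and let $l(\sigma)=\frac12\langle\sigma^\mu,\sigma_\mu\rangle$. Minkowski space is simply connected, so the reconstruction of \cite{CRS} is global: the smooth solutions of (\ref{EP}) are exactly the forms $\sigma=du\,u^{-1}$ with $u$ a wave map. Hence (\ref{EP}) has a global smooth solution for all compactly supported smooth data satisfying the spatial curvature constraint if and only if the metric is flat. By Milnor's theorem \cite[Theorem 1.5]{Mi}, this happens exactly when $\mathfrak g$ is the orthogonal sum of an abelian ideal and an abelian subalgebra acting on it by skew-symmetric maps.

For instance, let $G$ be the Heisenberg group, with an orthonormal basis in which the only nonzero bracket is $[E_1,E_2]=E_3$. Then (\ref{EP}) becomes
\begin{gather*}
\operatorname{div}\sigma^1=\sigma^2\cdot\sigma^3,\qquad\operatorname{div}\sigma^2=-\sigma^1\cdot\sigma^3,\qquad\operatorname{div}\sigma^3=0,\\
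d\sigma^1=d\sigma^2=0,\qquad d\sigma^3=\sigma^1\wedge\sigma^2.
\end{gather*}
Over $M=\R$ this system is a uniform rotation of $(\sigma^1,\sigma^2)$. Over $\R^{1+d}$ it has smooth solutions which blow up in finite time.

\end{document}
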